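\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\begin{document}

\title[Optimal pinching for complete submanifolds]{Optimal pinching and nonnegative Ricci curvature for complete submanifolds in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the optimal first pinching theorem for complete submanifolds $M^n\to\Sp^{n+p}$ with parallel mean curvature, in every dimension $n\ge3$ and every codimension. In the minimal case it says that $|A|^2\le n$ forces $M^n$ to be a great sphere, a covering of a Clifford torus, or the standard $\mathbb{CP}^2\subset\Sp^7$, which Ge, Jia \& Li recently proved for closed $M^n$. For hypersurfaces of constant mean curvature, compactness needs no pinching: if $\Ric\ge0$, then either $M^n$ covers a product $\Sp^1\times\Sp^{n-1}$ or its diameter is uniformly bounded. Both results rest on a conservation law for the Gauss map. Finally, we construct closed embedded minimal hypersurfaces with positive Ricci curvature and $|A|^2/n$ uniformly close to $7$. They disprove the last assertion of the stronger form of Chern's conjecture, that $|A|^2\ge5n$ implies $|A|^2\equiv5n$.
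\end{abstract}

\maketitle

\section{Introduction}

We write $\Sp^{m}\subset\R^{m+1}$ for the unit sphere and $\Sp^m(r)$ for a sphere of radius $r$. Manifolds are connected and have no boundary. For an isometric immersion $f:M^n\to\Sp^{n+p}$ with metric $g$ and second fundamental form $A$, we set
\[
\HH=\tfrac1n\tr A,\qquad H=|\HH|,\qquad \Phi=A-\HH g,\qquad \Phi_\HH=\ip{\Phi}{\HH}.
\]
We call $f$ \emph{PMC} if $\HH$ is parallel in the normal bundle. This includes minimal immersions and hypersurfaces of constant mean curvature.

Simons \cite{simons}, Lawson \cite{lawson} and Chern, do Carmo \& Kobayashi \cite{cdck} classified the closed minimal submanifolds with $|A|^2\le np/(2p-1)$. For $p\ge2$ the constant was raised to $2n/3$ by Li \& Li \cite{lili} and Chen \& Xu \cite{chenxu}. The optimal value for $n\ge3$, which is $n$, was reached only recently by Ge, Jia \& Li \cite{gjl}. Closed submanifolds with $\HH\ne0$ were treated by Xu \cite{xu}, Alencar \& do Carmo \cite{adc} and Santos \cite{santos}.

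All these proofs use the compactness of $M^n$. Magliaro, Mari, Roing \& Savas-Halilaj \cite{mmrs} replaced it by completeness in the theorems of \cite{simons,lawson,cdck,adc}, and in that of Santos when $n\le6$, under a stronger hypothesis. They change the metric conformally by a power of $u=b^2-|\Phi|^2$, where $b^2$ is the pinching constant, and they need $u$ to satisfy $\Delta u\le-2|\Phi|^2u$. Santos' condition does not produce such a function. Neither does the bound $|A|^2\le n$ when $p\ge2$: it lies beyond the range in which Simons' formula makes $|A|^2$ subharmonic, and the proof in \cite{gjl} is an integral identity.

Our purpose is to obtain the optimal theorem in the complete case. We keep only one consequence of the pinching, namely $\Ric\ge0$, and combine it with a conservation law. The model is the \emph{standard torus}\begin{equation}\label{torus}
T(r,s)=a+\Sp^1(s)\times\Sp^{n-1}(r)\subset\Sp^{n+p},\qquad |a|^2+r^2+s^2=1,
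\end{equation}
where the two factors are centred at the origin in orthogonal subspaces $\R^2$ and $\R^n$, and the vector $a$ is orthogonal to both. Its universal covering $\R\times\Sp^{n-1}(r)\to\Sp^{n+p}$ will be called a \emph{standard cylinder}. The cylinder carries a non-zero flux. It therefore cannot be capped off, and this rules out long submanifolds that only look like it far from a base point. For hypersurfaces we obtain a Bonnet--Myers theorem with no positive lower bound on the curvature.

\begin{theorem}\label{thmA}
For $n\ge3$ and $H_0\ge0$ there is a constant $D=D(n,H_0)$ with the following property. Let $f:M^n\to\Sp^{n+1}$ be a complete immersed hypersurface with constant mean curvature $H\le H_0$ and $\Ric\ge0$. Then either $f$ covers a standard torus, or the universal covering of $M^n$ is compact and has diameter at most $D$.

In particular, if $M^n$ is non-compact, then $f$ is a standard cylinder.
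\end{theorem}

\begin{remark}
Some comments are in order.
\begin{enumerate}[\rm(1)]
\item For $H=0$, the condition $\Ric\ge0$ says that each principal curvature satisfies $\lambda_i^2\le n-1$. It is much weaker than $\sum\lambda_i^2\le n$; see Theorem \ref{thmC}. For every $H$, the hypothesis of \cite[Theorem 1.1]{mmrs} implies $\Ric\ge0$.
\item The bound on $\Ric$ is sharp. The universal coverings of Otsuki's minimal hypersurfaces \cite{otsuki} close to the Clifford torus are not standard cylinders, and they satisfy $\Ric\ge-\eps$ and $|A|^2\le n+\eps$ with $\eps$ as small as we like.
\item By Lemma \ref{compactness} and Cheeger's finiteness theorem, the hypersurfaces of the second alternative form a smoothly precompact family, with finitely many diffeomorphism types. No assumption on area, index or embeddedness is needed. The constant $D$ comes from a compactness argument and is not explicit.
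\item Rigidity theorems for closed hypersurfaces of constant mean curvature now extend to complete ones whenever their hypotheses are local and imply $\Ric\ge0$. For instance, by Nomizu \& Smyth \cite{ns}, a complete one with $n\ge3$ and nonnegative sectional curvature is totally umbilic or covers a product of two spheres.
\end{enumerate}
\end{remark}

We turn to arbitrary codimension, and to our main result.

\begin{theorem}\label{thmB}
Let $n\ge3$, $p\ge1$, and let $f:M^n\to\Sp^{n+p}$ be a complete PMC immersion such that
\begin{equation}\label{pinch}
|\Phi|^2+\frac{n(n-2)}{\sqrt{n(n-1)}}\,|\Phi_\HH|\le n(1+H^2).
\end{equation}
Then either $\Phi\equiv0$ and $M^n$ is a totally umbilic sphere, or equality holds everywhere in \eqref{pinch} and one of the following occurs:
\begin{itemize}
\item[$i)$] $f$ covers a standard torus $T(r,s)$ with $r^2\le(n-1)s^2$;
\item[$ii)$] $M^n$ is a minimal Clifford torus $\Sp^k\times\Sp^{n-k}$, $2\le k\le n-2$, in a totally umbilic $(n+1)$-sphere of curvature $1+H^2$;
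\item[$iii)$] $n=4$ and $M^4$ is the standard minimal $\mathbb{CP}^2$ in a totally umbilic $7$-sphere of curvature $1+H^2$.
\end{itemize}
Conversely, equality holds in \eqref{pinch} in each of these three cases.
\end{theorem}

\begin{remark}\label{remB}
Here is how the theorem relates to earlier work.
\begin{enumerate}[\rm(1)]
\item For $H=0$, condition \eqref{pinch} is $|A|^2\le n$. In the complete case, \cite{mmrs} required $|A|^2\le np/(2p-1)$. The closed minimal case is the theorem of \cite{gjl}. We quote it as Theorem \ref{GJL} and use it only when the universal covering of $M^n$ is compact.
\item For $H>0$ and $p\ge2$, Santos' condition is \eqref{pinch} with $|\Phi|^2$ multiplied by $2-\frac1{p-1}$. Thus his theorem holds for complete submanifolds of every dimension $n\ge3$, under his original hypothesis. This removes both restrictions in \cite[Theorem 3.1]{mmrs}. It follows from Proposition \ref{noncompact} and \cite{santos}, without the use of \cite{gjl}.
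\item For $H>0$, the theorem of Alencar \& do Carmo holds with the same constant in every codimension; see Remark \ref{remAdC}.
\item The statement fails for $n=2$, as the Veronese surface shows. The sharp results in that dimension are in \cite{mmrs}.
\end{enumerate}
\end{remark}

Minimal isoparametric hypersurfaces have $|A|^2\in\{0,n,2n,3n,5n\}$, by M\"unzner's theorem \cite{munzner}. The stronger form of Chern's conjecture, due to Xu \& Xu and stated as Conjecture (C) in \cite{lxxz}, makes two predictions for a closed minimal hypersurface. First, if $|A|^2$ stays between two consecutive values of this list, then the hypersurface is isoparametric. Second, if $|A|^2\ge5n$ everywhere, then it is isoparametric and $|A|^2\equiv5n$. Our last result disproves the second prediction. It also shows that the compact hypersurfaces in Theorem \ref{thmA} need not be isoparametric.

\begin{theorem}\label{thmC}
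For every $\eta>0$ and infinitely many $n$, there is a closed embedded minimal hypersurface $M^n\subset\Sp^{n+1}$ on which
\[
(7-\eta)n\le|A|^2\le(7+\eta)n\qquad\text{and}\qquad\Ric\ge\big(\tfrac15-\eta\big)n.
\]
\end{theorem}

This does not affect the first prediction, nor Chern's conjecture for constant $|A|^2$. We also leave open whether Theorem \ref{thmA} has an analogue in higher codimension under the sole assumption $\Ric\ge0$.

\section{Proof of Theorem \ref{thmA}}

We begin with three lemmas, valid in any codimension. We regard $f$ as a map into $\R^{n+p+1}$ and identify tangent vectors with their images under $df$. The Euclidean second fundamental form is $B=A-gf$. If $f$ is PMC, then $\tr B=n(\HH-f)$ is parallel in the Euclidean normal bundle.

By Ruh \& Vilms \cite{rv}, the Gauss map of such an immersion is harmonic. The $1$-form in the first lemma is the Noether current of this harmonic map associated with a rotation. We use it in the way the balancing formula of Korevaar, Kusner \& Solomon \cite{kks} is used for surfaces in $\R^3$.

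\begin{lemma}\label{current}
Let $f:M^n\to\Sp^{n+p}$ be PMC, and let $K$ be a skew-symmetric endomorphism of $\R^{n+p+1}$. Then the $1$-form
\[
J(X)=\sum_{i=1}^n\ip{Ke_i}{B(X,e_i)},
\]
where $\{e_i\}$ is any orthonormal tangent frame, is divergence free.
\end{lemma}

\begin{proof}
We compute at the centre of a geodesic frame and write $B_{ij}=B(e_i,e_j)$. The Euclidean derivatives of $e_i$ and $B_{ij}$ along $e_j$ are $B_{ij}$ and $\nabla_j^\perp B_{ij}-\sum_l\ip{B_{ij}}{B_{lj}}e_l$. Therefore
\[
\operatorname{div}J=\sum_{i,j}\ip{KB_{ij}}{B_{ij}}+\sum_{i,j}\ip{Ke_i}{\nabla_j^\perp B_{ij}}-\sum_{i,l}\ip{Ke_i}{e_l}\sum_j\ip{B_{ij}}{B_{lj}}.
\]
The first and third sums vanish because $K$ is skew. The second vanishes because the Codazzi equation gives $\sum_j\nabla_j^\perp B_{ij}=\nabla_i^\perp\tr B=0$.
\end{proof}

The second lemma recognizes the model. Its first step is Moore's product lemma \cite{moore}.

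\begin{lemma}\label{cylinder}
Let $n\ge3$, and let $f:\R\times N^{n-1}\to\Sp^{n+p}$ be a PMC immersion of a complete Riemannian product. Suppose that there is a normal field $\zeta$ such that
\begin{equation}\label{shape}
A(\partial_t,X)=0,\qquad A(X,Y)=\ip{X}{Y}\zeta\qquad\text{for all }X,Y\in TN.
\end{equation}
Then $f$ is a standard cylinder.
\end{lemma}

\begin{proof}
The Euclidean derivative of $\partial_t$ along $X\in TN$ is $\nabla_X\partial_t+B(X,\partial_t)=0$. Hence $f(t,z)=\gamma(t)+G(z)$, where $\gamma$ has unit speed and $G$ is an isometric immersion of $N$. The second fundamental form of $G$ is $\ip{\cdot}{\cdot}(\zeta-f)$, so $G$ is totally umbilic and not totally geodesic. Since $N$ is complete and has dimension at least $2$, $G$ is an isometry onto a round sphere. Moving a constant vector from $G$ to $\gamma$, we may assume that this is the sphere $\Sp^{n-1}(r)$ centred at the origin of an $n$-dimensional linear subspace $E$.

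From $1=|\gamma(t)|^2+2\ip{\gamma(t)}{G(z)}+r^2$ for all $t$ and $z$, we see that $\gamma\perp E$ and that $|\gamma|$ is constant. Now $\tr B=\gamma''-(n-1)r^{-2}G$ is parallel, so its $t$-derivative $\gamma'''$ is tangent to $\R\times N$. Being orthogonal to $E$, it is a multiple of $\gamma'$. It follows that $|\gamma''|$ is constant and $\gamma'''=-|\gamma''|^2\gamma'$. As $\gamma$ is bounded, it runs along a circle:
\begin{equation}\label{circle}
\gamma(t)=a+s\cos(t/s)\,u_1+s\sin(t/s)\,u_2,
\end{equation}
with $u_1,u_2$ orthonormal. The vectors $a,u_1,u_2$ are orthogonal to $E$, and $a\perp u_1,u_2$ because $|\gamma|$ is constant.
\end{proof}

The third lemma is standard, and we only recall the argument.

\begin{lemma}\label{compactness}
Let $f_j:M_j^n\to\Sp^{n+p}$ be complete PMC immersions with uniformly bounded second fundamental forms, and let $o_j\in M_j$. Then, along a subsequence, there are a complete PMC immersion $f_\infty:M_\infty^n\to\Sp^{n+p}$, a point $o\in M_\infty$, an exhaustion $\{U_j\}$ of $M_\infty$ and embeddings $\varphi_j:U_j\to M_j$ with $\varphi_j(o)=o_j$, such that $f_j\circ\varphi_j\to f_\infty$ smoothly on compact sets.
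\end{lemma}

\begin{proof}
Since $B$ is bounded, each point has a neighbourhood which is the graph of a map $v$, with uniform $C^2$ bounds, over a ball of fixed radius in the tangent space. Put $h=\tr B$. The map $v$ solves a uniformly elliptic system $g^{kl}(Dv)\,\partial_{kl}v=\psi(Dv,h)$ with $\psi$ smooth. Because $h$ is parallel, $dh(X)=-\sum_l\ip{h}{B(X,e_l)}e_l$, so $h$ is uniformly Lipschitz. Applying Schauder estimates to the first equation and the second equation in turn bounds all derivatives of $v$. Thus the injectivity radii are bounded below and all derivatives of the curvature are bounded. The Cheeger--Gromov compactness theorem and the Arzel\`a--Ascoli theorem give the conclusion.
\end{proof}

We divide the proof of Theorem \ref{thmA} into three claims. Throughout, $n\ge3$, and a non-compact complete manifold has diameter $\infty$.

\noindent\textbf{Claim 1:} {\em Let $f:M^n\to\Sp^{n+1}$ be complete, with constant mean curvature and $\Ric\ge0$. If $M^n$ contains a line, then $f$ is a standard cylinder.}

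\begin{proof}[Proof of Claim 1]
By the Cheeger--Gromoll theorem \cite{cg}, $M=\R\times N$. At a given point, let $\{e_i\}$ be an orthonormal principal frame with principal curvatures $\lambda_i$, and write $\partial_t=\sum a_ie_i$. Since $\partial_t$ is parallel, the Gauss equation gives
\[
0=R(e_i,e_j)\partial_t=(1+\lambda_i\lambda_j)(a_je_i-a_ie_j),\qquad i\ne j.
\]
So if $a_i\ne0$, then $\lambda_i\lambda_j=-1$ for every $j\ne i$. Suppose that $a_i$ and $a_l$ are both non-zero, with $i\ne l$. Choosing $j\notin\{i,l\}$, we get $\lambda_i=-1/\lambda_j=\lambda_l$, and then $\lambda_i^2=\lambda_i\lambda_l=-1$, which is absurd. Hence $\partial_t=\pm e_i$ for some $i$, and the other principal curvatures all equal $-1/\lambda_i$. This is \eqref{shape}, and Lemma \ref{cylinder} applies.
\end{proof}

\noindent\textbf{Claim 2:} {\em Let $f_j:M_j^n\to\Sp^{n+p}$ be complete PMC immersions with $\Ric\ge0$, uniformly bounded mean curvature and $\diam M_j\to\infty$. For suitable base points, a subsequence converges to a complete PMC immersion $f_\infty$ whose domain has $\Ric\ge0$ and contains a line.}

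\begin{proof}[Proof of Claim 2]
The scalar curvature $n(n-1)+n^2H^2-|A|^2$ is nonnegative, so the second fundamental forms are uniformly bounded. Take minimizing geodesics in $M_j$ whose lengths tend to infinity, and apply Lemma \ref{compactness} at their midpoints. A subsequence of the geodesics converges to a line.
\end{proof}

\noindent\textbf{Claim 3:} {\em In the setting of Claim 2, suppose that each $M_j$ is simply connected and that $f_\infty$ is a standard cylinder. Then $M_j$ contains a line for all large $j$ in the subsequence.}

\begin{proof}[Proof of Claim 3]
Write $f_\infty(t,z)=\gamma(t)+z$, with $z\in\Sp^{n-1}(r)$ and $\gamma$ as in \eqref{circle}. Define $K$ by $Ku_1=u_2$, $Ku_2=-u_1$, and $K=0$ on the orthogonal complement of $u_1,u_2$. Let $J_j$ and $J_\infty$ be the corresponding $1$-forms from Lemma \ref{current}. On the cylinder $B(\partial_t,\cdot)$ vanishes in the spherical directions, so
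\[
J_\infty(\partial_t)=\ip{K\gamma'}{\gamma''}=\frac1s.
\]
Let $\Sigma_j=\varphi_j(\{0\}\times\Sp^{n-1}(r))$, and let $\nu_j$ be its unit normal in $M_j$ on the side of increasing $t$. By smooth convergence,
\begin{equation}\label{flux}
\int_{\Sigma_j}J_j(\nu_j)\longrightarrow\frac{\operatorname{vol}\Sp^{n-1}(r)}{s}>0.
\end{equation}
Since $M_j$ is simply connected, the embedded sphere $\Sigma_j$ separates it into two components. If one of them had compact closure, the integral in \eqref{flux} would vanish, by Lemma \ref{current} and the divergence theorem. So both components are unbounded for large $j$. Fix such a $j$ and take a divergent sequence of points in each component. The minimizing geodesics joining corresponding points all meet the compact set $\Sigma_j$, and a subsequence of them converges to a line.
\end{proof}

Suppose now that no constant $D$ has the property in Theorem \ref{thmA}. Passing to universal coverings, we find simply connected hypersurfaces $f_j:M_j\to\Sp^{n+1}$ which satisfy the hypotheses, are not standard cylinders, and have $\diam M_j\to\infty$. The limit given by Claim 2 is a standard cylinder, by Claim 1. By Claim 3, $M_j$ contains a line for some $j$. Claim 1 then shows that $f_j$ is a standard cylinder, a contradiction. The last assertion of the theorem follows because the only non-compact covering of $\Sp^1\times\Sp^{n-1}$ is the universal one. \qed

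\begin{remark}
The codimension enters only through Claim 1. The argument therefore applies to any condition on PMC immersions which implies $\Ric\ge0$, passes to smooth limits, and for which Claim 1 holds. We show next that \eqref{pinch} is such a condition.
\end{remark}

\section{The higher-codimensional case}

For $f:M^n\to\Sp^{n+p}$ with $n\ge3$, put
\[
c_n=\frac{n(n-2)}{\sqrt{n(n-1)}},\qquad P=|\Phi|^2+c_n|\Phi_\HH|-n(1+H^2),
\]
so that \eqref{pinch} reads $P\le0$. We need a form of Leung's Ricci estimate \cite{leung} that keeps track of the remainder.

\begin{lemma}\label{ricci}
Let $\{e_i\}$ be an orthonormal tangent frame, let $\Phi_{ij}=\Phi(e_i,e_j)$, and let $\Psi$ be the traceless part of the restriction of $\Phi$ to $e_1^\perp$. Then
\begin{equation}\label{ricid}
\begin{split}
\Ric(e_1,e_1)+\frac{n-1}nP={}&\frac{n-2}n\sum_{j\ge2}|\Phi_{1j}|^2+\frac{n-1}n|\Psi|^2\\
&+(n-2)\Big(\ip{\Phi_{11}}{\HH}+\sqrt{\tfrac{n-1}n}\,|\Phi_\HH|\Big),
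\end{split}
\end{equation}
and each of the three terms on the right is nonnegative.
\end{lemma}

\begin{proof}
The Gauss equation gives
\[
\Ric(e_1,e_1)=(n-1)(1+H^2)+(n-2)\ip{\Phi_{11}}{\HH}-\sum_{j\ge1}|\Phi_{1j}|^2.
\]
Since $\Phi$ is traceless,
\[
|\Phi|^2=\frac n{n-1}|\Phi_{11}|^2+2\sum_{j\ge2}|\Phi_{1j}|^2+|\Psi|^2.
\]
Together these give \eqref{ricid}. The same decomposition for the traceless form $\Phi_\HH$ yields $|\Phi_\HH|^2\ge\frac n{n-1}\ip{\Phi_{11}}{\HH}^2$, so the last term is nonnegative.
\end{proof}

\begin{proposition}\label{noncompact}
Let $n\ge3$, and let $f:M^n\to\Sp^{n+p}$ be a complete PMC immersion satisfying \eqref{pinch}. If the universal covering of $M^n$ is non-compact, then $f$ covers a standard torus with $r^2\le(n-1)s^2$. A standard torus satisfies \eqref{pinch} if and only if $r^2\le(n-1)s^2$, and in that case $P\equiv0$.
\end{proposition}

\begin{proof}
By Lemma \ref{ricci}, $P\le0$ implies $\Ric\ge0$. Suppose first that a complete PMC immersion with $P\le0$ contains a line. Its domain splits as $\R\times N$. For $e_1=\partial_t$ the left side of \eqref{ricid} is nonpositive, so $\Psi=0$ and $\Phi_{1j}=0$ for $j\ge2$. This is \eqref{shape}, and by Lemma \ref{cylinder} the immersion is a standard cylinder. Thus Claim 1 holds for the condition $P\le0$.

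Now let $\tilde f$ be the lift of $f$ to the universal covering, and apply Claim 2 to the constant sequence $f_j=\tilde f$. The limit satisfies $P\le0$ and contains a line, so it is a standard cylinder. By Claim 3, the domain of $\tilde f$ contains a line. Hence $\tilde f$ is a standard cylinder, and $f$ covers a standard torus.

On $T(r,s)$, take $e_1$ tangent to the circle, and let $u$ and $v$ be the outward radial unit vectors of the two factors. Then $B(e_1,e_1)=-u/s$, and $B(e_j,e_j)=-v/r$ for $j\ge2$. Hence
\begin{equation}\label{phitorus}
\Phi_{11}=\frac{n-1}n\Big(\frac vr-\frac us\Big),\qquad
\ip{\Phi_{11}}{\HH}=\frac{n-1}{n^2}\Big(\frac1{s^2}-\frac{n-1}{r^2}\Big).
\end{equation}
Moreover $\Ric(e_1,e_1)$, $\Psi$ and the $\Phi_{1j}$ with $j\ge2$ vanish, and $\sqrt{(n-1)/n}\,|\Phi_\HH|=|\ip{\Phi_{11}}{\HH}|$. By \eqref{ricid}, $P=0$ if $\ip{\Phi_{11}}{\HH}\le0$, and $P>0$ otherwise.
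\end{proof}

For closed minimal submanifolds we use the following result. Its proof combines divergence identities with sum-of-squares certificates verified in exact arithmetic.

\begin{theorem}[Ge, Jia \& Li {\cite[Theorem 1.2 and Remark 1.3]{gjl}}]\label{GJL}
Let $M^n\to\Sp^{n+q}$, $n\ge3$, be a closed minimal immersion with $|A|^2\le n$ which is not totally geodesic. Then $|A|^2\equiv n$. Up to an ambient isometry, a totally geodesic inclusion and a finite covering, the immersion is a Clifford torus $\Sp^k(\sqrt{k/n})\times\Sp^{n-k}(\sqrt{(n-k)/n})\subset\Sp^{n+1}$, $1\le k\le n-1$, or $n=4$ and it is the standard embedding $\mathbb{CP}^2\subset\Sp^7$.
\end{theorem}

It is stated in \cite{gjl} for $q\ge2$, and the case $q=1$ follows by a totally geodesic inclusion.

\begin{proof}[Proof of Theorem \ref{thmB}]
By Proposition \ref{noncompact}, we may assume that the universal covering of $M$ is compact. The spheres and the submanifolds in $ii)$ and $iii)$ are embedded and simply connected, so we may replace $M$ by its universal covering. We distinguish two cases.

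\textbf{Case 1:} $H=0$. Then $|A|^2\le n$, and Theorem \ref{GJL} gives the conclusion. The values $k=1$ and $k=n-1$ do not occur, since $M$ is compact and simply connected.

\textbf{Case 2:} $H>0$. We show that $\Phi_\HH\equiv0$, by a computation of the kind used in \cite{xu,santos}. The unit normal field $\xi=\HH/H$ is parallel. Hence $\Phi_\xi=\ip{\Phi}{\xi}$ is a traceless Codazzi tensor, and by the Ricci equation it commutes with all shape operators. Let $\{e_i\}$ diagonalize $\Phi_\xi$, with eigenvalues $\mu_i$. Simons' formula for Codazzi tensors \cite{cy} is
\[
\tfrac12\Delta|\Phi_\xi|^2=|\nabla\Phi_\xi|^2+Z,\qquad Z=\tfrac12\sum_{i,j}(\mu_i-\mu_j)^2K_{ij},
\]
where $K_{ij}$ is the sectional curvature of $e_i\wedge e_j$. If $\mu_i\ne\mu_j$, then $A(e_i,e_j)=0$, and so
\[
K_{ij}=1+H^2+H(\mu_i+\mu_j)+\ip{\Phi_{ii}}{\Phi_{jj}}.
\]
Using $\sum\mu_i=0$ and $\sum\Phi_{ii}=0$, we obtain
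\[
Z=n(1+H^2)|\Phi_\xi|^2+nH\sum_i\mu_i^3-\Big|\sum_i\mu_i\Phi_{ii}\Big|^2.
\]
The last square is at most $|\Phi_\xi|^2|\Phi|^2$. Okumura's lemma \cite{okumura} states that $n|\sum\mu_i^3|\le c_n|\Phi_\xi|^3$, with equality only if $n-1$ of the $\mu_i$ coincide. Since $|\Phi_\HH|=H|\Phi_\xi|$, it follows that
\[
Z\ge-P|\Phi_\xi|^2\ge0.
\]
As $M$ is compact, $\nabla\Phi_\xi\equiv0$ and $Z\equiv0$.

If $\Phi_\xi\ne0$, then equality holds in Okumura's lemma, so the parallel tensor $\Phi_\xi$ has a simple eigenvalue. Because $M$ is simply connected, its eigenline is spanned by a parallel unit vector field, and this field is the gradient of a function. That function has no critical point, which is impossible on a compact manifold. Therefore $\Phi_\xi\equiv0$.

The Euclidean derivative of $\HH$ is now $-H^2\,df$, so $w=\HH+H^2f$ is a constant vector, with $\ip{f}{w}=H^2$ and $|w|^2=H^2(1+H^2)$. Thus $f(M)$ lies in the totally umbilic hypersphere $\{\ip{x}{w}=H^2\}$, whose curvature is $1+H^2$ and whose mean curvature vector along $f$ is $\HH$. In this hypersphere $M$ is minimal, with second fundamental form $\Phi$, and \eqref{pinch} becomes $|\Phi|^2\le n(1+H^2)$. If $p=1$, then $\Phi=0$. If $p\ge2$, we rescale the hypersphere and apply Case 1.

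Finally, in cases $ii)$ and $iii)$ we have $\Phi_\HH=0$ and $|\Phi|^2=n(1+H^2)$, so $P\equiv0$. For case $i)$ this was shown in Proposition \ref{noncompact}.
\end{proof}

\begin{remark}\label{remAdC}
Let $H>0$ and $n\ge3$, and let $b(n,H)$ be the positive root of $x^2+c_nHx-n(1+H^2)$. Suppose that a complete PMC submanifold of any codimension satisfies $|\Phi|\le b(n,H)$ and is not totally umbilic. Since $|\Phi_\HH|\le H|\Phi|$, condition \eqref{pinch} holds. It holds with equality by Theorem \ref{thmB}, and this forces $|\Phi_\HH|=H|\Phi|>0$. So we are in case $i)$, and $\Phi$ takes values in the line of $\HH$. By \eqref{phitorus} we have $\Phi_{11}\perp a$, while $\ip{\HH}{a}=|a|^2$. Hence $a=0$, and the submanifold covers a torus $\Sp^1(\sqrt{1-r^2})\times\Sp^{n-1}(r)$ in a great $\Sp^{n+1}$.
\end{remark}

\section{Proof of Theorem \ref{thmC}}

We first construct a compact self-shrinker $\Sigma\subset\R^m$ with $|A_\Sigma|^2$ close to $3$. We then pull a small perturbation of it back to a sphere of much larger dimension, by the quadratic map of a Clifford system. Clifford systems were brought into this subject by Ferus, Karcher \& M\"unzner \cite{fkm}, whose isoparametric hypersurfaces are the pull-backs of round spheres. Pulling back further symmetry in this way is the idea behind Radeschi's composed foliations \cite{radeschi}. The shrinker is a tube of the same kind as those of Angenent \cite{angenent} and McGrath \cite{mcgrath}.

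For a compact hypersurface of Euclidean space we use the outward unit normal $\nu$. In this section $h$ denotes the sum of its principal curvatures, which is positive on spheres.

\noindent\textbf{Step 1:} {\em The self-shrinker.} Let $k\ge2$, $m=6k$ and $\delta=(k-1)^{-1/2}$. For $y=(y^1,\dots,y^6)\in(\R^k)^6=\R^m$, put $z_i=|y^i|-\delta^{-1}$. A compact hypersurface $\Gamma\subset\{z\in\R^6:|z|<\delta^{-1}\}$ determines an $O(k)^6$-invariant hypersurface $\Sigma=\{y:z\in\Gamma\}$. The principal curvatures of $\Sigma$ are the five of $\Gamma$, together with
\begin{equation}\label{extra}
\frac{\delta\nu_i}{1+\delta z_i},\qquad i=1,\dots,6,
\end{equation}
each repeated $\delta^{-2}$ times. Here $\nu=(\nu_1,\dots,\nu_6)$ is the normal of $\Gamma$. Consequently
\begin{equation}\label{shrinker}
h_\Sigma-\ip{y}{\nu}=h_\Gamma-\sum_{i=1}^6\nu_iz_i\,\frac{2+\delta z_i}{1+\delta z_i}=:E_\delta(\Gamma).
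\end{equation}
The operator $E_\delta$ is smooth in $\delta$ near $0$, and $E_0(\Gamma)=h_\Gamma-2\ip{z}{\nu}$ vanishes on $\Gamma_0=\Sp^5(\sqrt{5/2})$. On normal graphs over $\Gamma_0$, the linearization of $E_0$ is $-(\Delta+4)$. The eigenvalues of $-\Delta$ on $\Gamma_0$ are $\frac25\ell(\ell+4)=0,2,\frac{24}5,\dots$, so this operator is invertible from $C^{2,\alpha}$ to $C^{0,\alpha}$.

By the implicit function theorem, for large $k$ there is a solution $\Gamma_\delta$ of $E_\delta=0$ at which the linearization is still invertible, and $\Gamma_\delta\to\Gamma_0$ in $C^{2,\alpha}$ as $k\to\infty$. Let $\Sigma_k$ be the associated hypersurface of $\R^m$, with principal curvatures $\kappa_i$. Each principal curvature of $\Gamma_0$ has square $2/5$. The curvatures \eqref{extra} tend to zero, and the sum of their squares, with multiplicity, tends to $|\nu|^2=1$. Hence, uniformly on $\Sigma_k$,
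\begin{equation}\label{limits}
\sum_i\kappa_i^2\to3,\qquad\max_i\kappa_i^2\to\tfrac25\qquad\text{as }k\to\infty.
\end{equation}

\noindent\textbf{Step 2:} {\em The minimal hypersurface.} Fix a large $k$. For infinitely many $N$ there are symmetric $N\times N$ matrices $P_1,\dots,P_m$ with $P_\alpha P_\beta+P_\beta P_\alpha=2\delta_{\alpha\beta}I$; see \cite{fkm}. They are traceless. For a unit vector $\theta\in\R^m$, the matrix $P_\theta=\sum\theta_\alpha P_\alpha$ is an involution. Put $n=N-2$ and $\eps=1/N$, and define maps from $\Sp^{n+1}$ to $\R^m$ by
\[
Q_\alpha(x)=\ip{P_\alpha x}{x},\qquad y=\sqrt{N/2}\,Q.
\]
We write $Q_\theta=\ip{Q}{\theta}$. On $\Sp^{n+1}$,
\[
\nabla y_\alpha=\sqrt{2N}\,(P_\alpha x-Q_\alpha x),\qquad\nabla^2y_\alpha=\sqrt{2N}\,\big(\ip{P_\alpha\,\cdot}{\cdot}-Q_\alpha g\big),
\]
and therefore
\begin{equation}\label{gram}
\ip{\nabla y_\alpha}{\nabla y_\beta}=2N(\delta_{\alpha\beta}-2\eps y_\alpha y_\beta),\qquad\Delta y_\alpha=-2Ny_\alpha.
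\end{equation}
In particular, $y$ is a submersion where $|y|^2<N/2$.

If $N>2m$, the image of $Q$ contains the unit ball. Indeed, given $\theta$, take unit vectors $x_\pm$ with $P_\theta x_\pm=\pm x_\pm$. The eigenspaces have dimension $N/2$, so we may take $x_-$ orthogonal to $P_1x_+,\dots,P_mx_+$. Then $Q(\cos t\,x_++\sin t\,x_-)=\cos(2t)\,\theta$.

Let $\Sigma\subset\{|y|^2<N/2\}$ be a compact embedded hypersurface, with signed distance function $d$. Then $M=y^{-1}(\Sigma)$ is a non-empty closed embedded hypersurface, and it is the zero set of $\phi=d\circ y$. Along $M$, put $\sigma^2=1-2\eps\ip{y}{\nu}^2=1-Q_\nu^2$. Then
\begin{equation}\label{hess}
\begin{gathered}
\nabla\phi=\sqrt{2N}\,(P_\nu x-Q_\nu x),\qquad|\nabla\phi|^2=2N\sigma^2,\\
\nabla^2\phi=D^2d(dy,dy)+\sqrt{2N}\,\big(\ip{P_\nu\,\cdot}{\cdot}-Q_\nu g\big).
\end{gathered}
\end{equation}
We have $D^2d(\nu,\cdot)=0$ and $\ip{P_\nu\nabla\phi}{\nabla\phi}=-Q_\nu|\nabla\phi|^2$, while \eqref{gram} gives $dy(\nabla\phi)=2N(\nu-2\eps\ip{y}{\nu}y)$. It follows that
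\begin{align*}
\frac{\Delta\phi}{2N}&=h_\Sigma-2\eps D^2d(y,y)-\ip{y}{\nu},\\
\frac{\nabla^2\phi(\nabla\phi,\nabla\phi)}{2N|\nabla\phi|^2}&=\frac{4\eps^2\ip{y}{\nu}^2}{\sigma^2}D^2d(y,y)-2\eps\ip{y}{\nu}.
\end{align*}
The hypersurface $M$ is minimal exactly when these two quantities agree, that is, when
\begin{equation}\label{reduced}
h_\Sigma-\ip{y}{\nu}+2\eps\left(\ip{y}{\nu}-\frac{A_\Sigma(y^\top,y^\top)}{1-2\eps\ip{y}{\nu}^2}\right)=0.
\end{equation}
Here $A_\Sigma$ is the restriction of $D^2d$ to $T\Sigma$, and $y^\top$ is the tangential part of $y$.

Equation \eqref{reduced} is invariant under $O(m)$. For $O(k)^6$-invariant $\Sigma$ it is therefore a second order equation for $\Gamma$, smooth in $\eps$, which reduces to $E_\delta(\Gamma)=0$ at $\eps=0$. By Step 1 and the implicit function theorem, for all large $N$ it has a solution, and these solutions converge to $\Sigma_k$ in $C^{2,\alpha}$ as $N\to\infty$. The corresponding $M$ is minimal, and hence smooth. We keep one of its components.

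\noindent\textbf{Step 3:} {\em The curvature.} We keep $k$ fixed and let $N\to\infty$. All error terms below are uniform on $M$, with constants depending on $k$. By \eqref{hess}, the second fundamental form of $M$ is, up to sign, $\sigma^{-1}(A'+A'')$, where
\[
A'=\sqrt{2N}\,A_\Sigma(L\,\cdot,L\,\cdot),\qquad L=\frac{dy|_{TM}}{\sqrt{2N}},\qquad A''=\big(\ip{P_\nu\,\cdot}{\cdot}-Q_\nu g\big)\big|_{TM},
\]
and $\sigma=1+O(\eps)$.

By \eqref{gram}, the map $L:TM\to T\Sigma$ satisfies $LL^*=I+O(\eps)$. So $A'$ has rank at most $m-1$, and apart from zeros its eigenvalues are $\sqrt{2N}\,(\kappa_i+o(1))$. Next, $P_\nu$ is a traceless orthogonal involution of $\R^N$, the space $TM$ has codimension $2$ in $\R^N$, and $Q_\nu=O(N^{-1/2})$. So $A''$ has operator norm at most $2$, and $|A''|^2=N+O(1)$. In particular $\ip{A'}{A''}=O(\sqrt N)$. If $\lambda_j$ are the principal curvatures of $M$, we conclude that
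\[
\frac{|A|^2}n=1+2\sum_i\kappa_i^2+o(1),\qquad\frac{\max_j\lambda_j^2}n\le2\max_i\kappa_i^2+o(1).
\]
By \eqref{limits}, if we take first $k$ and then $N$ large, the right-hand sides are as close as we wish to $7$ and to $4/5$. The eigenvalues of the Ricci tensor of $M$ are $n-1-\lambda_j^2$, and Theorem \ref{thmC} follows. \qed

\begin{thebibliography}{99}

\bibitem{adc} H. Alencar and M. do Carmo, \emph{Hypersurfaces with constant mean curvature in spheres}, Proc. Amer. Math. Soc. \textbf{120} (1994).

\bibitem{angenent} S. Angenent, \emph{Shrinking doughnuts}, in: Nonlinear diffusion equations and their equilibrium states, 3, Birkh\"auser, 1992.

\bibitem{cg} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971).

\bibitem{chenxu} Q. Chen and S. Xu, \emph{Rigidity of compact minimal submanifolds in a unit sphere}, Geom. Dedicata \textbf{45} (1993).

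\bibitem{cy} S.-Y. Cheng and S.-T. Yau, \emph{Hypersurfaces with constant scalar curvature}, Math. Ann. \textbf{225} (1977).

\bibitem{cdck} S.-S. Chern, M. do Carmo and S. Kobayashi, \emph{Minimal submanifolds of a sphere with second fundamental form of constant length}, in: Functional analysis and related fields, Springer, 1970.

\bibitem{fkm} D. Ferus, H. Karcher and H. F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. \textbf{177} (1981).

\bibitem{gjl} J. Ge, K. Jia and F. Li, \emph{The first gap for minimal submanifolds in spheres}, arXiv:2611.08126.

\bibitem{kks} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. \textbf{30} (1989).

\bibitem{lawson} H. B. Lawson, \emph{Local rigidity theorems for minimal hypersurfaces}, Ann. of Math. \textbf{89} (1969).

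\bibitem{leung} P.-F. Leung, \emph{An estimate on the Ricci curvature of a submanifold and some applications}, Proc. Amer. Math. Soc. \textbf{114} (1992).

\bibitem{lili} A.-M. Li and J. Li, \emph{An intrinsic rigidity theorem for minimal submanifolds in a sphere}, Arch. Math. \textbf{58} (1992).

\bibitem{lxxz} J. Li, H. Xu, Z. Xu and E. Zhao, \emph{On Chern conjecture for complete minimal hypersurfaces with constant scalar curvature in spheres}, arXiv:2611.40480.

\bibitem{mmrs} M. Magliaro, L. Mari, F. Roing and A. Savas-Halilaj, \emph{Sharp pinching theorems for complete submanifolds in the sphere}, J. Reine Angew. Math. (2024).

\bibitem{mcgrath} P. McGrath, \emph{Closed mean curvature self-shrinking surfaces of generalized rotational type}, preprint, 2015.

\bibitem{moore} J. D. Moore, \emph{Isometric immersions of Riemannian products}, J. Differential Geom. \textbf{5} (1971).

\bibitem{munzner} H. F. M\"unzner, \emph{Isoparametrische Hyperfl\"achen in Sph\"aren I, II}, Math. Ann. \textbf{251} (1980) and \textbf{256} (1981).

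\bibitem{ns} K. Nomizu and B. Smyth, \emph{A formula of Simons' type and hypersurfaces with constant mean curvature}, J. Differential Geom. \textbf{3} (1969).

\bibitem{okumura} M. Okumura, \emph{Hypersurfaces and a pinching problem on the second fundamental tensor}, Amer. J. Math. \textbf{96} (1974).

\bibitem{otsuki} T. Otsuki, \emph{Minimal hypersurfaces in a Riemannian manifold of constant curvature}, Amer. J. Math. \textbf{92} (1970).

\bibitem{radeschi} M. Radeschi, \emph{Clifford algebras and new singular Riemannian foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem{rv} E. Ruh and J. Vilms, \emph{The tension field of the Gauss map}, Trans. Amer. Math. Soc. \textbf{149} (1970).

\bibitem{santos} W. Santos, \emph{Submanifolds with parallel mean curvature vector in spheres}, T\^ohoku Math. J. \textbf{46} (1994).

\bibitem{simons} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968).

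\bibitem{xu} H.-W. Xu, \emph{A rigidity theorem for submanifolds with parallel mean curvature in a sphere}, Arch. Math. \textbf{61} (1993).

\end{thebibliography}

\end{document}
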